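\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\sph}{\widehat{\mathbb C}}
\newcommand{\disk}{\mathbb D}
\newcommand{\uc}{\mathbb S}
\newcommand{\si}{\sigma}
\newcommand{\vp}{\varphi}
\newcommand{\e}{\varepsilon}
\newcommand{\sm}{\setminus}
\newcommand{\val}{\operatorname{val}}
\newcommand{\eval}{\operatorname{eval}}

\begin{document}

\title{Wandering branch points of rational maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By Thurston's No Wandering Triangles Theorem, a point at which three external rays of a quadratic polynomial land is preperiodic or precritical. Kiwi, and Blokh and Levin, bounded the valence and the number of the exceptions for polynomials of degree $d$. We prove that the same bound holds for every rational map of degree $d$ with connected Julia set, the rays being taken in all Fatou components: the sum of the numbers (valence $-\,2$) over the wandering non-precritical branch orbits is at most $d-2$. In particular, Thurston's theorem holds for all quadratic rational maps with connected Julia set. The bound also covers wandering non-separating continua, and it is part of an extension of the Fatou--Shishikura inequality.
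\end{abstract}

\maketitle

\section{Introduction}

A point of a Julia set is a \emph{branch point} if it can be reached from the Fatou set in at least three essentially different ways. Branch points arise naturally along periodic and critical orbits, and it is a basic question about the topology of Julia sets whether there are any others. Thurston \cite{thu} proved that for quadratic polynomials there are none. This No Wandering Triangles Theorem underlies his model of the Mandelbrot set, and he posed the problem of extending it.

For polynomials of degree $d$ with connected Julia set the answer is known. Kiwi \cite{kiw} showed that at most $d$ rays land at a non-precritical point with infinite orbit. Blokh and Levin \cite{bl} showed that, if such points have disjoint orbits and valences $m_i\ge3$, then $\sum(m_i-2)\le d-2$. Childers \cite{chi} related this sum to recurrent critical chords. Blokh, Childers, Levin, Oversteegen and Schleicher \cite{bclos} replaced points by continua and included the sum in the polynomial Fatou--Shishikura inequality. Wandering branch points do exist for cubic polynomials, by a theorem of Blokh and Oversteegen \cite{bo} (see also \cite{bcr}).

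For rational maps, wandering continua have been studied in the postcritically finite case (see, e.g., \cite{cg}) and when they are components of the Julia set \cite{pt,cpy,zen}. To our knowledge, the problem of bounding wandering branch points has remained open, even in degree two. The polynomial theory starts from one completely invariant basin whose boundary is the Julia set, and neither feature survives. Rays may come to a point from different Fatou components, including Siegel disks. Two rays of a basin which land together may pull back to rays of two different components, so the chords joining their angles need not form an invariant lamination. Finally, there are $2d-2$ critical points to be accounted for instead of $d-1$.

In this paper we solve the problem for all rational maps with connected Julia set. We make no assumption on critical orbits, neutral cycles or local connectivity. Let $W\ge1$ be the sum of the numbers (valence $-\,2$) over a collection of wandering branch orbits. We show that these orbits are paid for \emph{twice}: they require $W+1$ critical points in attracting or parabolic basins, and also $W+1$ distinct infinite critical orbits in the Julia set. Hence the polynomial bound
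\[
W\le d-2
\]
holds for rational maps. More precisely, if there are $N_0$ cycles of attracting or parabolic Fatou components and $N_1$ irrationally indifferent cycles, then
\[
N_0+W+\max\{N_1,\,W+1\}\le 2d-2 .
\]
This adds wandering branch points to Shishikura's inequality \cite{shi}. The cubic examples of \cite{bo} give equality. We do not study sharpness for $d\ge4$. Nor do we prove that the maximum can be replaced by a sum, as it can for polynomials \cite{bclos}.

Both estimates come from one counting lemma, which uses only forward images of chords. Its idea, to compare the number of branch points of a tree with the length of the critical orbits spanning it, is that of the growing trees of Levin \cite{lev} and Blokh--Levin \cite{bl}. Critical chords obtained as limits of edges of wandering polygons are used in \cite{kiw,chi}; for a single fixed basin our first estimate is essentially contained in \cite{chi}. The new steps are the reduction to one basin, the estimate for cycles of basins, which is additive in their degrees, and the estimate by critical orbits in the Julia set.

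Section~\ref{s:def} contains the definitions and the statements. In Section~\ref{s:sec} we pass from wandering continua to polygons. The count is carried out in Section~\ref{s:count}, and the inequality is deduced in Section~\ref{s:fs}. In Section~\ref{s:quad} we apply it to quadratic maps, Newton maps and disconnected Julia sets.

\section{Rays and valence: basic definitions}\label{s:def}

\subsection{Preliminaries}\label{ss:pre}

General references are \cite{mil,pom}. Except in Corollary~\ref{c:disc}, $f$ is a rational map of degree $d\ge2$ with connected Julia set $J$. Then every Fatou component is simply connected. By Sullivan's theorem \cite{sul} and the classification of periodic components, it is eventually mapped to an attracting (possibly superattracting) basin, a parabolic basin or a Siegel disk.

For each Fatou component $U$ fix a Riemann map $\vp_U:\disk\to U$ and a copy $\uc_U$ of the counterclockwise oriented circle $\partial\disk$. Call $\vp_U(0)$ the \emph{center} of $U$; for a Siegel disk we take it to be the periodic point. The \emph{ray} of $U$ with \emph{angle} $a\in\uc_U$ is the $\vp_U$-image $R_a$ of the radius ending at $a$. Its \emph{limit set} is the continuum $\overline{R_a}\sm R_a\subset J$.

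By the Koebe distortion theorem, hyperbolic disks in $U$ of a fixed radius have small spherical diameter near $\partial U$. Hence we have the following fact.

\smallskip
\noindent$(*)$ \emph{The cluster set of $\vp_U$ along any curve tending to $a$ non-tangentially, or in any Stolz angle at $a$, is the limit set of $R_a$.}
\smallskip

The map $\vp_{f(U)}^{-1}\circ f\circ\vp_U$ is a finite Blaschke product. If $k_U$ is its degree, then $U$ contains $k_U-1$ critical points, counted with multiplicity. The product restricts to a covering $\si:\uc_U\to\uc_{f(U)}$ and is conformal at the points of the circle. In particular, it takes non-tangential curves to non-tangential curves, and so do its local inverses.

On the circle of a Siegel disk the first return map of $\si$ is a rotation. For an attracting or parabolic basin it is conjugate, preserving orientation, to $\theta\mapsto K\theta$ on $\mathbb R/\mathbb Z$ with $K\ge2$. This is well known: the Julia set of the corresponding Blaschke product is the whole circle, in the parabolic case because the hyperbolic distance between consecutive points of an orbit tends to zero. Pulling this coordinate back along the cycle, we identify all circles of the cycle with $\mathbb R/\mathbb Z$ so that
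\begin{equation}\label{e:aff}
\si(\theta)=k_U\theta+c_U\qquad(\theta\in\uc_U)
\end{equation}
for some constants $c_U$. The length $|I|$ of an arc refers to these coordinates.

A continuum may be a single point. It is \emph{non-separating} if its complement in $\sph$ is connected. By Moore's theorem, collapsing finitely many disjoint non-separating continua of $J$ to points yields a sphere. We use this repeatedly: a ray whose limit set lies in a collapsed continuum becomes an arc landing at the corresponding point.

\subsection{Wandering collections}

\begin{dfn}[Valence]
Let $Q\subset J$ be a continuum. A \emph{ray of $Q$} is a ray of any Fatou component whose limit set is contained in $Q$. The number $\val(Q)\le\infty$ of rays of $Q$ is the \emph{valence} of $Q$.
\end{dfn}

By $(*)$ the valence does not depend on the Riemann maps. For a point $x$, Lindel\"of's theorem shows that $\val(x)$ is the number of accesses to $x$ from the Fatou set.

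\begin{lem}\label{l:bij}
Suppose that $f$ is injective on an open neighborhood $D$ of a continuum $Q\subset J$. Then $\si$ maps the angles of the rays of $Q$ bijectively onto the angles of the rays of $f(Q)$.
\end{lem}

\begin{proof}
By $(*)$, if $R_a$ is a ray of $Q$, then $R_{\si(a)}$ is a ray of $f(Q)$. Conversely, let $R_b$ be a ray of $f(Q)$. A short enough tail of $R_b$ lies in $f(D)$ and has $d$ distinct lifts under $f$. They correspond to the $d$ angles $a$ with $\si(a)=b$, and by $(*)$ each lift has the same limit set as the corresponding ray $R_a$. A lift has its limit set in $Q$ if and only if it eventually coincides with the lift given by $(f|_D)^{-1}$. So exactly one of the rays $R_a$ is a ray of $Q$.
\end{proof}

\begin{dfn}[Wandering collection]
Continua $Q_1,\dots,Q_s\subset J$ form a \emph{wandering collection} if the sets $f^n(Q_i)$, $1\le i\le s$, $n\ge0$, are non-separating and pairwise disjoint.
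\end{dfn}

For large $n$ the continuum $f^{n+1}(Q_i)$ contains no critical values, so it has a Jordan neighborhood without critical values. Its preimage therefore consists of $d$ disjoint non-separating continua, near each of which $f$ is injective, and $f^n(Q_i)$ is one of them. By Lemma~\ref{l:bij}, $\val(f^n(Q_i))$ is constant for large $n$. As in \cite{bclos}, we call this constant the \emph{eventual valence} $\eval(Q_i)$, and we call $Q_i$ a \emph{branch continuum} if $\eval(Q_i)\ge3$. If $x$ is a point whose orbit is infinite and contains no critical point, then $\eval(x)=\val(x)$, again by Lemma~\ref{l:bij}.

Call two critical points equivalent if their forward orbits meet. Let $\nu$ be the number of equivalence classes of critical points which lie in $J$ and have infinite orbits. For a cycle $\mathcal C$ of attracting or parabolic Fatou components, let
\[
\kappa(\mathcal C)=\sum_{U\in\mathcal C}(k_U-1)
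\]
be the number of critical points in it. By Fatou's theorem $\kappa(\mathcal C)\ge1$.

\begin{thm}\label{t:main}
Let $Q_1,\dots,Q_s$, $s\ge1$, be a wandering collection of branch continua, and put $W=\sum_i(\eval(Q_i)-2)$. Then the following holds.
\begin{enumerate}
\item For each $i$ and all large $n$, the rays of $f^n(Q_i)$ lie in one Fatou component. It belongs to an attracting or parabolic cycle, which we say \emph{carries} $Q_i$.
\item If a cycle $\mathcal C$ carries at least one $Q_i$, then the sum of the numbers $\eval(Q_i)-2$ over all $Q_i$ carried by $\mathcal C$ is at most $\kappa(\mathcal C)-1$.
\item $W\le\nu-1$.
\end{enumerate}
\end{thm}

\begin{thm}\label{t:fs}
In the setting of Theorem~\ref{t:main}, let $N_0$ be the number of cycles of attracting or parabolic Fatou components, and let $N_1$ be the number of irrationally indifferent cycles. Then
\[
N_0+W+\max\{N_1,\,W+1\}\le 2d-2 .
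\]
In particular, $W\le d-2$.
\end{thm}

\section{Polygons and sectors}\label{s:sec}

To prove Theorem~\ref{t:main} we need several lemmas on the position of rays in the sphere. Choose finite numbers $m_i$ with $3\le m_i\le\eval(Q_i)$. Replacing the $Q_i$ by forward images, we may assume the following.
\begin{itemize}
\item None of the continua $Q_{i,n}=f^n(Q_i)$ contains a critical value.
\item There is a set $A_{i,0}$ of $m_i$ angles of rays of $Q_i$, all these rays lying in periodic Fatou components.
\end{itemize}
Put $A_{i,n}=\si^n(A_{i,0})$. By Lemma~\ref{l:bij} this is a set of $m_i$ angles of rays of $Q_{i,n}$. The sets $A_{i,n}$ are pairwise disjoint, because the continua are.

\subsection{Wandering branch continua belong to one basin}

Let $Q$ be one of the $Q_{i,n}$, and let $R_a\ne R_b$ be rays of $Q$ in the same component $U$. Write $I=(a,b)$ for the positively oriented open arc of $\uc_U$ from $a$ to $b$. When $Q$ is collapsed, the set $\Gamma(I)=R_a\cup R_b\cup Q$ becomes a Jordan curve. Thus $\sph\sm\Gamma(I)$ has two components. One of them meets $U$ exactly in the rays with angles in $I$, with the center removed. We call it the \emph{sector} $S(I)$. The other one is $S((b,a))$.

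Let $Q^*\ne Q$ be another of the continua $Q_{i,n}$. It is disjoint from $\Gamma(I)$, so it lies in one of the two sectors. Consequently,
\begin{equation}\label{e:side}
\text{if $R_c\subset U$ is a ray of $Q^*$, then }\ c\in I\iff Q^*\subset S(I).
\end{equation}
In particular, the angles in $\uc_U$ of the rays of $Q$ and of $Q^*$ are \emph{unlinked}, i.e., their convex hulls in $\overline\disk$ are disjoint.

\begin{lem}\label{l:one}
Each set $A_{i,n}$ lies in a single circle $\uc_U$, and $U$ is an attracting or parabolic basin.
\end{lem}

\begin{proof}
It is enough to consider $A_{i,0}$. Let $g$ be an iterate of $f$ which fixes all components containing the corresponding rays, and put $P_j=g^j(Q_i)$.

Suppose that three of the rays lie in three different components. Then each of $P_0,P_1,P_2$ has a ray in each of these components. After collapsing $P_0,P_1,P_2$, these nine rays form an embedding of $K_{3,3}$ in the sphere, which is impossible.

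Suppose that two of the rays lie in $U$ and a third lies in $V\ne U$. Then each $P_j$ has a ray in $V$ and two rays in $U$, whose angles $a_j\ne b_j$ are the iterates of $a_0,b_0$. The component $V$ lies in one of the two sectors bounded by $R_{a_j}\cup R_{b_j}\cup P_j$. Let $I_j$ be the arc of the other sector. For $l\ne j$ the set $V\cup P_l$ is connected and disjoint from $\Gamma(I_j)$, so it is disjoint from $S(I_j)$. By \eqref{e:side}, neither $a_l$ nor $b_l$ belongs to $\overline{I_j}$. Hence the arcs $I_j$ are pairwise disjoint, and the distance between $a_j$ and $b_j$ tends to $0$. This is impossible, since the map induced by $g$ on $\uc_U$ is a rotation or multiplies small distances by an integer $K\ge2$.

So all the rays lie in one component $U$. If $U$ were a Siegel disk, the convex hulls of the iterates of $A_{i,0}$ in $\uc_U$ would be infinitely many disjoint congruent polygons of positive area in $\overline\disk$, a contradiction.
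\end{proof}

From now on we call the sets $A_{i,n}$ \emph{polygons}. A \emph{hole} of a polygon $A\subset\uc_U$ is a component of $\uc_U\sm A$, and an \emph{edge} is the chord joining the endpoints of a hole.

\begin{lem}\label{l:order}
The bijection $\si:A_{i,n}\to A_{i,n+1}$ preserves cyclic order.
\end{lem}

\begin{proof}
Put $Q=Q_{i,n}$ and $Q'=Q_{i,n+1}$, and collapse $Q$ in the source and $Q'$ in the target. Then $f$ induces an orientation preserving homeomorphism from a neighborhood of the point $Q$ to a neighborhood of the point $Q'$. Take short tails of the rays with angles in $A_{i,n+1}$ and lift them by this homeomorphism. The lifts have the same cyclic order at $Q$ as the tails have at $Q'$.

In the disk coordinate, the lifts end at the points of $A_{i,n}$. Extend them to arcs from the center which have no other common points in $\disk$. For such arcs, the cyclic order of their endpoints on the circle equals their cyclic order at the center. In the collapsed sphere, this is the reverse of their cyclic order at $Q$. The same applies to the rays of $Q'$, and the lemma follows.
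\end{proof}

Thus, if $I=(a,b)$ is a hole of $A_{i,n}$, then $I'=(\si(a),\si(b))$ is a hole of $A_{i,n+1}$. We call it the \emph{successor} of $I$. For $I\subset\uc_U$ we have $|I|\ne1/k_U$, since $\si(a)\ne\si(b)$. If $|I|<1/k_U$, then $I'=\si(I)$ and $|I'|=k_U|I|$ by \eqref{e:aff}. Call $I$ \emph{long} if $|I|>1/k_U$; this is equivalent to $\si$ being non-injective on $I$. The product of the numbers $k_U$ over a cycle is at least $2$, and lengths are at most $1$. Hence
\begin{equation}\label{e:long}
\text{infinitely many iterated successors of any hole are long.}
\end{equation}

\subsection{Pulling back sectors}

For a hole $I\subset\uc_U$ put
\[
X(I)=S(I)\sm U .
\]
The map $f$ need not send rays to rays, so we first check that $X(I)$ can be defined using other curves.

Let $I=(a,b)$ be a hole of $A_{i,n}$ and let $Q=Q_{i,n}$. Call a crosscut $\gamma$ of $\disk$ from $a$ to $b$ \emph{admissible} if it is non-tangential at both ends. By $(*)$, the set $\vp_U(\gamma)\cup Q$ becomes a Jordan curve when $Q$ is collapsed. Let $\Delta_\gamma$ be the component of $\disk\sm\gamma$ adjacent to $I$. Let $S_\gamma$ be the side of the Jordan curve which contains $\vp_U(\Delta_\gamma)$. Then $S_\gamma\cap U=\vp_U(\Delta_\gamma)$, and $S_\gamma$ lies to the right of the curve when $\gamma$ is oriented from $a$ to $b$.

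\begin{lem}\label{l:ind}
For every admissible $\gamma$ we have $S_\gamma\sm U=X(I)$.
\end{lem}

\begin{proof}
The two radii ending at $a$ and $b$ form an admissible crosscut $\gamma_0$ with $S_{\gamma_0}=S(I)$. Near its ends, the linear homotopy from $\gamma_0$ to $\gamma$ stays in Stolz angles. By $(*)$ it gives a homotopy of loops in $U\cup\{Q\}$ in the collapsed sphere.

Choose $u\in\disk$ so close to a point of $(b,a)$ that the homotopy avoids $u$ and $u\notin\Delta_\gamma\cup\Delta_{\gamma_0}$. Regard $\vp_U(u)$ as the point at infinity. A point outside $U\cup Q$ belongs to $S_\gamma$ if and only if the corresponding loop has non-zero winding number about it. The same holds for $S_{\gamma_0}$, and the homotopy does not change this number.
\end{proof}

\begin{lem}\label{l:pull}
If $X(I')$ contains no critical value of $f$, then $I$ is not long and $f(X(I))\subset X(I')$.
\end{lem}

\begin{proof}
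Let $I=(a,b)\subset\uc_U$ correspond to the continuum $Q$, and put $U'=f(U)$, $Q'=f(Q)$. Choose an admissible crosscut $\gamma'$ for $I'$ so close to $I'$ that $\vp_{U'}(\Delta_{\gamma'}\cup\gamma')$ contains no critical value. Collapse $Q'$ in the target and the $d$ components of $f^{-1}(Q')$ in the source. Then $f$ induces a branched covering of spheres. By Lemma~\ref{l:ind}, the closed Jordan domain $\overline{S_{\gamma'}}$ contains none of its critical values. Hence there is an inverse branch $g$, a homeomorphism of $\overline{S_{\gamma'}}$ onto its image, with $g(Q')=Q$.

The curve $g(\vp_{U'}(\gamma'))$ lies in one Fatou component, and both of its ends have limit sets in $Q$. By $(*)$ and Lemma~\ref{l:bij}, this component is $U$, and the curve is $\vp_U(\gamma)$ for an admissible crosscut $\gamma$ from $a$ to $b$. Since $g$ preserves orientation, $g(S_{\gamma'})=S_\gamma$.

It follows that the Blaschke product of $U$ is injective on $\Delta_\gamma$. It is a local homeomorphism at the points of $I$, so $\si$ is injective on $I$, and $I$ is not long. Moreover, $\vp_{U'}(\Delta_{\gamma'}\cup\gamma')$ is a connected subset of the Fatou set, so $g$ maps it into $U$. Therefore $f(S_\gamma\sm U)\subset S_{\gamma'}\sm U'$. By Lemma~\ref{l:ind} this is the required inclusion.
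\end{proof}

\begin{lem}\label{l:disj}
Let $I_1\subset\uc_U$ and $I_2\subset\uc_V$ be holes. The sectors $S(I_1)$ and $S(I_2)$ are disjoint in each of the following cases:
\begin{enumerate}
\item $U=V$ and $I_1\cap I_2=\emptyset$;
\item $U\ne V$, the sector $S(I_1)$ does not contain $V$, and the sector $S(I_2)$ does not contain $U$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $P_1,P_2$ be the continua corresponding to $I_1,I_2$. In case (1), the two rays in $\Gamma(I_2)$ are disjoint from $S(I_1)$. So is $P_2$, either because $P_2=P_1$ or by \eqref{e:side}. In case (2), the connected set $V\cup P_2$ contains $\Gamma(I_2)$, avoids $\Gamma(I_1)$, and is not contained in $S(I_1)$.

Thus in both cases the connected set $S(I_1)$ is disjoint from $\Gamma(I_2)$. It contains the rays with angles in $I_1$, apart from the center, and in both cases these rays are disjoint from $S(I_2)$. Hence $S(I_1)\cap S(I_2)=\emptyset$.
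\end{proof}

\section{Counting holes}\label{s:count}

\subsection{The counting lemma}

In this subsection we consider the polygons $A_{i,n}$ with $i$ in some non-empty set of indices, and their holes. Put $w=\sum(m_i-2)\ge1$, the sum being taken over these indices.

\begin{lem}\label{l:count}
Suppose that a set $Y(I)$ is assigned to every hole $I$. Suppose also that there are sets $M_0\subset M_1\subset\dots$, an integer $r\ge0$ and a constant $C$ with the following properties.
\begin{enumerate}
\item[(a)] If $Y(I)$ meets $M_t$, then $Y(I')$ meets $M_{t+1}$.
\item[(b)] If $I$ is long, then $Y(I')$ meets $M_0$.
\item[(c)] For every $n$, a family of pairwise disjoint holes $I$ such that each $Y(I)$ meets $M_n$ has at most $rn+C$ members.
\end{enumerate}
Then $w\le r-1$.
\end{lem}

\begin{proof}
Call a hole of $A_{i,j}$ a hole of \emph{generation} $j$. The holes form finitely many sequences $I_0,I_1,\dots$ with $I_{j+1}=I_j'$. By \eqref{e:long} and (b), in each sequence there are infinitely many $l$ such that $Y(I_l)$ meets $M_0$. For such $l$, property (a) shows that
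\begin{equation}\label{e:age}
Y(I_j)\text{ meets }M_{j-l}\quad\text{for all }j\ge l.
\end{equation}
Fix $j_0$ so that each sequence has such an index $l\le j_0$.

Let $L>j_0$ be an integer. We claim that, for all large $n$, the set $Y(I)$ meets $M_n$ for every hole $I$ of generation $j$ with $j_0\le j\le n+L$. Indeed, in a given sequence choose an index $l\ge L$ as above, and let $n\ge l$. If $l\le j\le n+L$, then $j-l\le n$ and \eqref{e:age} applies. If $j_0\le j<l$, apply \eqref{e:age} with the index not exceeding $j_0$, and use $j\le n$.

Now take the polygons of generations $j_0,\dots,n+L$. Call a hole of one of them \emph{empty} if it contains none of the others. Empty holes are pairwise disjoint. To count them, fix a circle which contains some of these polygons. Form a graph whose vertices are the convex hulls of these polygons and the components of their complement in $\overline\disk$, and join two vertices if they share an edge of a polygon. Since the polygons are unlinked, this graph is a tree. An $m$-gon is a vertex of degree $m$, and the vertices of degree one correspond to the empty holes. A finite tree has $2+\sum(\deg v-2)$ vertices of degree one, where the sum is over the vertices $v$ of degree at least $3$. Summing over the circles, we find at least $(n+L-j_0+1)w$ empty holes.

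By the claim and (c),
\[
(n+L-j_0+1)\,w\le rn+C
\]
for all large $n$. If $w\ge r$, this gives $L-j_0+1\le C$. But $L$ is arbitrary, while $j_0$ and $C$ do not depend on it. Hence $w<r$.
\end{proof}

\subsection{Critical points in the basins}

\begin{prop}\label{p:kappa}
Suppose that a cycle $\mathcal C$ contains the rays of at least one polygon. Then $\sum(m_i-2)\le\kappa(\mathcal C)-1$, the sum being over all $i$ for which the polygons $A_{i,n}$ lie in the circles of $\mathcal C$.
\end{prop}

\begin{proof}
We consider only the circles of $\mathcal C$. A non-degenerate chord is \emph{critical} if its endpoints have the same $\si$-image, which we call the image of the chord. Let $\Lambda$ be the set of critical chords which are limits of edges of polygons, and let $\Theta$ be the set of their images. Edges do not cross each other, and crossing is an open condition. Hence a chord of $\Lambda$ crosses neither an edge nor another chord of $\Lambda$.

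Chords of $\Lambda$ in $\uc_U$ with different images are therefore disjoint. Any $q$ of them cut the disk into $q+1$ pieces, each of which meets the circle in arcs whose total length is a positive multiple of $1/k_U$. Thus $q\le k_U-1$, and $|\Theta|\le\kappa(\mathcal C)$.

We claim that there is $\delta>0$ such that $I'$ meets $\Theta$ whenever $I$ is long and $|I'|<\delta$. Otherwise there is a sequence of distinct long holes $I=(a,b)$ with $|I'|\to0$ and $I'\cap\Theta=\emptyset$. Passing to a subsequence, we may assume that they lie in one circle $\uc_U$, that $a\to\alpha$ and $b\to\beta$, and that $|I|=(q+|I'|)/k_U$ with a fixed integer $1\le q\le k_U-1$. Then $\beta=\alpha+q/k_U$, so the chord $\alpha\beta$ belongs to $\Lambda$.

Write $a=\alpha+x$ and $b=\beta+y$ with $x,y\to0$. Then $y-x=|I'|/k_U>0$. A point is an endpoint of at most two holes, so eventually $x\ne0$ and $y\ne0$. If $x$ and $y$ had the same sign, the edge $ab$ would cross $\alpha\beta$. Hence $x<0<y$, and the arc
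\[
I'=(\si(\alpha)+k_Ux,\ \si(\alpha)+k_Uy)
\]
contains $\si(\alpha)\in\Theta$. This contradiction proves the claim.

Periodic angles are dense, so there is a finite union $E$ of periodic orbits of $\si$ which meets every open arc of length at least $\delta$. Put
\[
Y(I)=I,\qquad M_t=E\cup\Theta\cup\si(\Theta)\cup\dots\cup\si^t(\Theta).
\]
Property (b) of Lemma~\ref{l:count} follows from the claim and the choice of $E$. Property (a) follows from (b) if $I$ is long, and from $I'=\si(I)$ otherwise. Property (c) holds with $r=\kappa(\mathcal C)$, because $|M_n|\le\kappa(\mathcal C)(n+1)+|E|$. The lemma gives the result.
\end{proof}

\subsection{Critical orbits in the Julia set}

\begin{prop}\label{p:nu}
We have $\sum_{i=1}^s(m_i-2)\le\nu-1$.
\end{prop}

\begin{proof}
Let $M_0$ be the set of critical values of $f$. Put
\[
Y(I)=X(I),\qquad M_t=M_0\cup f(M_0)\cup\dots\cup f^t(M_0).
\]
By Lemma~\ref{l:pull}, either $X(I')$ meets $M_0$, or $I$ is not long and $f(X(I))\subset X(I')$. This gives properties (a) and (b) of Lemma~\ref{l:count}.

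Let us verify (c) with $r=\nu$. Let $\mathcal F$ be the family of Fatou components which meet a critical orbit or whose circles contain a polygon. It is finite by Sullivan's theorem. Take pairwise disjoint holes $I$ such that each $X(I)$ meets $M_n$, and discard those for which $X(I)$ meets a member of $\mathcal F$. If $X(I)$ meets a Fatou component, then it contains that component. So by Lemma~\ref{l:disj}(1), for each pair $U,V\in\mathcal F$ at most one of our holes $I\subset\uc_U$ has $X(I)\cap V\ne\emptyset$. Thus at most $|\mathcal F|^2$ holes are discarded.

By Lemma~\ref{l:disj}, the sectors of the remaining holes are pairwise disjoint. Each of them contains a point of $M_n\cap J$, since $M_n\sm J$ is covered by members of $\mathcal F$. Finally, the definition of $\nu$ gives $|M_n\cap J|\le\nu n+C_0$ with $C_0$ independent of $n$. This proves (c), and Lemma~\ref{l:count} applies.
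\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Proposition~\ref{p:nu} holds for every choice of finite numbers $m_i$ with $3\le m_i\le\eval(Q_i)$. Hence all eventual valences are finite, and we may take $m_i=\eval(Q_i)$. Then $A_{i,n}$ consists of the angles of all rays of $Q_{i,n}$. Now (1) is Lemma~\ref{l:one}, (2) is Proposition~\ref{p:kappa}, and (3) is Proposition~\ref{p:nu}.
\end{proof}

\section{The extended Fatou--Shishikura inequality}\label{s:fs}

Let $\kappa$ be the sum of $\kappa(\mathcal C)$ over all attracting and parabolic cycles of components. The next lemma is a form of Shishikura's theorem \cite{shi}. We include a proof in the case we need, based on his perturbation by a polynomial.

\begin{lem}\label{l:irr}
If $f$ has an attracting or parabolic cycle, then $N_1\le2d-2-\kappa$.
\end{lem}

\begin{proof}
Let $B$ be the union of the full basins of the attracting and parabolic cycles. Choose the coordinate so that $\infty$ belongs to $B$, is not periodic, and does not lie on a critical orbit. There are finitely many non-repelling cycles. Take a polynomial $h$ of degree at least $2$ which vanishes on all of them, has $h'=-1$ on the irrationally indifferent ones, and vanishes to high order on the others. For small $\e>0$ put
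\[
\psi_\e(z)=z+\e h(z),\qquad f_\e=\psi_\e\circ f .
\]

The non-repelling cycles of $f$ are cycles of $f_\e$. The multiplier of an irrationally indifferent cycle of period $p$ is multiplied by $(1-\e)^p$, so this cycle becomes attracting. At the attracting and parabolic cycles, $f_\e$ agrees with $f$ to high order. Hence these cycles have open trapping disks or attracting petals which do not depend on small $\e$, and which every $f$-orbit in $B$ eventually enters.

The critical values of $f_\e$ are the points $\psi_\e(v)$, where $v$ is a critical value of $f$, together with the critical values of $\psi_\e$. The latter tend to $\infty$ as $\e\to0$. Indeed, the finite critical points $z$ of $\psi_\e$ tend to $\infty$, and $\psi_\e(z)=z-h(z)/h'(z)$ at these points.

The $f$-orbits of $\infty$ and of the critical values of $f$ avoid $f^{-1}(\infty)$, and $f_\e\to f$ locally uniformly off this set. So, for small $\e$, the critical values of $\psi_\e$ and the points $\psi_\e(v)$ with $v\in B$ enter the trapping disks or petals under iteration of $f_\e$. Each of the $N_1$ new attracting cycles attracts a critical value of $f_\e$, which must therefore be $\psi_\e(v)$ with $v\notin B$. There are at most $2d-2-\kappa$ such values $v$.
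\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:fs}]
Every attracting or parabolic cycle of components contains a critical point. Together with parts (1) and (2) of Theorem~\ref{t:main}, this gives $N_0\ge1$ and $N_0+W\le\kappa$. By part (3),
\[
W+1\le\nu\le2d-2-\kappa .
\]
By Lemma~\ref{l:irr}, also $N_1\le2d-2-\kappa$. Adding these estimates gives the inequality. Since $N_0\ge1$, it implies $2W+2\le2d-2$.
\end{proof}

\section{Quadratic rational maps and other applications}\label{s:quad}

First we state the extension of the theorems of Thurston and Kiwi.

\begin{cor}\label{c:quad}
Let $f$ be a rational map of degree $d$ with connected Julia set. A point of the Julia set which is neither preperiodic nor precritical has at most $d$ accesses from the Fatou set. If $f$ has only two critical points, in particular if $d=2$, then such a point has at most two accesses, and $f$ has no wandering branch continua.
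\end{cor}

\begin{proof}
If such a point $x$ has at least three accesses, then $\{x\}$ is a wandering branch continuum with $W=\val(x)-2$. So $\val(x)\le d$ by Theorem~\ref{t:fs}. By Theorem~\ref{t:main}, a map with a wandering branch continuum has two distinct critical points in $J$ and a third in the Fatou set.
\end{proof}

\begin{cor}
Let $f$ be the Newton map of a polynomial with $d\ge2$ distinct roots. Then $W\le(d-3)/2$ for every non-empty wandering collection of branch continua. In particular, there are no wandering branch continua if $d\le4$.
\end{cor}

\begin{proof}
The map $f$ has degree $d$ and at least $d$ attracting fixed points. Its Julia set is connected by \cite{shi2}. Theorem~\ref{t:fs} gives $d+2W+1\le2d-2$.
\end{proof}

Finally, we drop the assumption that $J$ is connected. We use the following theorem of McMullen \cite[Theorem~3.4]{mcm}. Let $K$ be a component of the Julia set of a rational map $F$, not a point, with $F(K)=K$. Then there are a rational map $g$ of degree at least two and a quasiconformal homeomorphism of $\sph$ which carries $K$ onto the Julia set of $g$ and conjugates $F|_K$ to the restriction of $g$ to its Julia set.

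\begin{cor}\label{c:disc}
Let $f$ be any rational map of degree at least two, and let $K$ be a periodic component of its Julia set. Let $x_1,\dots,x_s\in K$, $s\ge1$, be non-precritical points with infinite, pairwise disjoint orbits. Suppose that $x_i$ has $m_i\ge3$ accesses from $\sph\sm K$. Then
\[
\sum_{i=1}^s(m_i-2)\le\nu_K-1,
\]
where $\nu_K$ is the number of equivalence classes of critical points of $f$ with infinite orbits in the cycle of $K$.
\end{cor}

\begin{proof}
Let $p$ be the period of $K$. Apply McMullen's theorem to $F=f^p$, and identify $K$ with the Julia set of $g$. The homeomorphism preserves accesses. At a critical point of $g$ in $K$ the map $g|_K$ is not locally injective, so this point is critical for $f^p$. Hence the $x_i$ are not precritical for $g$. Also, the $f$-orbit of every critical point of $g$ in $K$ contains a critical point of $f$.

If the $f$-orbits of two points of $K$ meet, then so do their $f^p$-orbits. Thus the number $\nu$ for $g$ is at most $\nu_K$, and the claim follows from Theorem~\ref{t:main}(3).
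\end{proof}

By a theorem of Zeng \cite{zen}, a wandering Julia component which meets the boundary of a Fatou component is a point. So the only non-degenerate components which are not eventually mapped to one covered by Corollary~\ref{c:disc} are the buried wandering ones. We make no claim about these.

\begin{thebibliography}{99}

\bibitem{bclos} A. Blokh, D. Childers, G. Levin, L. Oversteegen, D. Schleicher, \emph{An extended Fatou--Shishikura inequality and wandering branch continua for polynomials}, Adv. Math. \textbf{288} (2016), 1121--1174.

\bibitem{bl} A. Blokh, G. Levin, \emph{An inequality for laminations, Julia sets and ``growing trees''}, Ergodic Theory Dynam. Systems \textbf{22} (2002), 63--97.

\bibitem{bo} A. Blokh, L. Oversteegen, \emph{Wandering gaps for weakly hyperbolic polynomials}, in: Complex Dynamics: Families and Friends, A K Peters, 2009.

\bibitem{bcr} X. Buff, J. Canela, P. Roesch, \emph{Julia sets with a wandering branching point}, arXiv:1801.09539.

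\bibitem{chi} D. Childers, \emph{Wandering polygons and recurrent critical leaves}, Ergodic Theory Dynam. Systems \textbf{27} (2007), 87--107.

\bibitem{cg} G. Cui, Y. Gao, \emph{Wandering continua for rational maps}, arXiv:1404.7606.

\bibitem{cpy} G. Cui, W. Peng, L. Yang, \emph{Wandering Julia components of cubic rational maps}, arXiv:2308.15125.

\bibitem{kiw} J. Kiwi, \emph{Wandering orbit portraits}, Trans. Amer. Math. Soc. \textbf{354} (2002), 1473--1485.

\bibitem{lev} G. Levin, \emph{On backward stability of holomorphic dynamical systems}, Fund. Math. \textbf{158} (1998), 97--107.

\bibitem{mcm} C. McMullen, \emph{Automorphisms of rational maps}, in: Holomorphic Functions and Moduli I, Springer, 1988, 31--60.

\bibitem{mil} J. Milnor, \emph{Dynamics in one complex variable}, 3rd ed., Princeton University Press, 2006.

\bibitem{pt} K. Pilgrim, Tan Lei, \emph{Rational maps with disconnected Julia set}, Ast\'erisque \textbf{261} (2000), 349--384.

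\bibitem{pom} Ch. Pommerenke, \emph{Boundary behaviour of conformal maps}, Springer, 1992.

\bibitem{shi} M. Shishikura, \emph{On the quasiconformal surgery of rational functions}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{20} (1987), 1--29.

\bibitem{shi2} M. Shishikura, \emph{The connectivity of the Julia set and fixed points}, in: Complex Dynamics: Families and Friends, A K Peters, 2009.

\bibitem{sul} D. Sullivan, \emph{Quasiconformal homeomorphisms and dynamics I}, Ann. of Math. (2) \textbf{122} (1985), 401--418.

\bibitem{thu} W. Thurston, \emph{On the geometry and dynamics of iterated rational maps}, in: Complex Dynamics: Families and Friends, A K Peters, 2009.

\bibitem{zen} J. Zeng, \emph{Wandering exposed Julia components of rational maps}, arXiv:2610.31055.

\end{thebibliography}

\end{document}
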